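\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\KL}{\operatorname{KL}}
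\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Lower deviations at speed $n\log n$]{Lower Deviations at Speed $n\log n$ on Random Regular Graphs and Applications to Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{random regular graphs, spin glasses, large deviations, typical processes}

\begin{abstract}
We determine the speed of lower large deviations for spin systems on random $d$-regular graphs. For every system with finitely many spin values, at positive or zero temperature, the probability that the free energy falls $xn$ below its typical value is at most $n^{-(x/D-o(1))n}$, where $D$ is the oscillation of the pair interaction. The speed $n\log n$ is exact whenever such deviations are possible, and the constant $1/D$ cannot be improved in general. The underlying result is that every set of graphs of probability $n^{-\theta n}$ contains a graph which carries any given typical process after $\theta n+o(n)$ edges are rewired. As an application we prove the Dotsenko--Franz--M\'ezard identity for the $\pm J$ spin glass on the Bethe lattice, predicted by Parisi and Rizzo, for negative moments of order up to a constant times $\log n$.
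\end{abstract}
\maketitle

\section{Introduction}

Dotsenko, Franz and M\'ezard \cite{DFM} predicted that, in the Sherrington--Kirkpatrick model without external field, all negative moments of the partition function are governed by the typical free energy. Equivalently, a deficit of order $n$ in $\log Z$ should be superexponentially unlikely. Talagrand \cite{Tal} reduced this to the existence of many nearly orthogonal states, and Jagannath \cite{Jag} constructed such states for generic mixed $p$-spin models whose overlap distribution charges zero. The predicted speed of these deviations is $n^2$ \cite{PR1}, and bounds at that speed are known for spherical models \cite{HS}. Parisi and Rizzo \cite{PR2} extended the prediction on negative moments to the $\pm J$ spin glass on a random regular graph. They also observed that the speed cannot be $n^2$ there, because there are only $e^{O(n\log n)}$ samples. This leaves the following question.
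\begin{quote}
How unlikely is it that the free energy of a random regular graph is smaller than its typical value by an amount of order $n$?
\end{quote}
The question applies equally to the independence number and the maximum cut. The method of bounded differences gives the bound $e^{-cx^2n}$ for a deviation of size $xn$. For the upper tails of these two parameters the speed $n$ is correct, since a random regular graph is nearly bipartite with probability $e^{-O(n)}$.

We show that the lower tail has speed $n\log n$, for every spin system. No convexity is assumed, and no formula for the free energy is used. Informally, an adversary who chooses the graph can spoil a typical configuration only at a price of a factor $n$ in probability for each spoiled edge. We give the definitions in Section~\ref{sec:defs} and the results in Section~\ref{sec:results}.

\subsection{The notion of a typical process}\label{sec:defs}
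Fix $d\ge3$. Throughout, $N=dn$ is even and $\cH=[n]\times[d]$ is the set of half-edges. A \emph{graph} is a perfect matching of $\cH$, and $\Omega_n$ is the set of graphs. A uniform element of $\Omega_n$ is the configuration model. It is simple with probability bounded away from zero \cite{Wor}, so our upper bounds on probabilities also hold for uniform simple $d$-regular graphs.

To include spin glasses we allow \emph{signs} $s\in\{\pm1\}^{\cH}$, and give the edge $e=hh'$ the sign $J_e=s_hs_{h'}$. Colours lie in a finite set $\Sigma$ with an involution $a\mapsto-a$. If the involution is the identity, the signs play no role. Unless stated otherwise, $G$ and $s$ are uniform and independent.

Let $T$ be the $d$-regular tree with root $o$, and let $B_R$ be the ball of radius $R$ around $o$. A \emph{process} is a law $\mu$ on $\Sigma^T$ that is invariant under automorphisms of $T$ and under the global change of sign. We write $\mu_R$ for its marginal on $B_R$.

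Given $c\in\Sigma^{n}$, the \emph{view} from a vertex $v$ is the universal cover of $G$ rooted at $v$, in which a vertex lying over $u$ has colour $c_u$ times the product of the edge signs along its path from the root. Choose $v$ uniformly, identify its view with $T$ uniformly at random, and apply a uniform global sign. The resulting law is a process, denoted by $L(G,s,c)$. We write $\|\cdot\|$ for total variation distance.

\begin{defn}[\cite{BS,BBS}]
A process $\mu$ is \emph{typical} if for all $R$ and $\eps>0$,
\[
\limsup_{n\to\infty}\prob\big(\exists c:\ \|L_R(G,s,c)-\mu_R\|\le\eps\big)>0 .
\]
\end{defn}

\subsection{Statement of main results}\label{sec:results}

\begin{thm}\label{thm:main}
Let $\mu$ be typical, and let $R\ge1$, $\eps>0$ and $\theta\ge0$. For all large $n$ the following holds. For every $s$ and every $\cA\subset\Omega_n$ with $|\cA|\ge n^{-\theta n}|\Omega_n|$, there are $G\in\cA$, $G'\in\Omega_n$ and $c\in\Sigma^n$ such that
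\[
|G\setminus G'|\le(\theta+\eps)n\qquad\text{and}\qquad\|L_R(G',s,c)-\mu_R\|\le\eps .
\]
\end{thm}

A \emph{spin system} consists of a function $\Phi_1$ on $\Sigma$ and a non-constant symmetric function $\Phi_2$ on $\Sigma^2$, with $\Phi_1(-a)=\Phi_1(a)$ and $\Phi_2(-a,-b)=\Phi_2(a,b)$. Put $D=\max\Phi_2-\min\Phi_2$ and
\[
\cE_{G,s}(c)=\sum_v\Phi_1(c_v)+\sum_{e=uv\in G}\Phi_2(c_u,J_ec_v),\qquad Z(G,s)=\sum_ce^{\cE_{G,s}(c)} .
\]
Let $F(G,s)$ denote either $\log Z(G,s)$ or $\max_c\cE_{G,s}(c)$.

\begin{thm}\label{thm:tail}
For every spin system, $F/n$ converges in probability to a constant $F_*$, and for every $x>0$,
\[
\limsup_{n\to\infty}\frac1{n\log n}\log\prob\Big(\min_sF(G,s)\le(F_*-x)n\Big)\le-\frac xD .
\]
\end{thm}

For many models the existence of $F_*$ is known from interpolation (see \cite{BGT}). For general models it was conjectured in \cite{HLS,BBS}. We do not assume it, and it comes out of the proof. The next result shows that both the speed and the constant are optimal.

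\begin{thm}\label{thm:sharp}
\begin{enumerate}
\item Suppose that some signed $d$-regular graph $\Gamma$ on $k$ vertices has $x_0:=F_*-F(\Gamma)/k>0$. Then for $0<x<x_0$,
\[
\liminf_{n\to\infty}\frac1{n\log n}\log\prob\big(F\le(F_*-x)n\big)\ge-\frac{dx}{2x_0}.
\]
If $\Gamma$ is simple, this also holds for uniform simple graphs.
\item For every $d$ there is a spin system with $D=1$ such that, for $F=\max\cE$ and $0<x<1/3$,
\[
\prob\big(F\le(F_*-x)n\big)=n^{-(x+o(1))n}.
\]
\end{enumerate}
\end{thm}

If no such $\Gamma$ exists, then $F\ge F_*n$ always. Thus lower deviations either do not occur or have speed exactly $n\log n$.

\section{Applications to Spin Glasses and Optimization}

\subsection{Models on regular graphs}
In each of the following examples, Theorems~\ref{thm:tail} and~\ref{thm:sharp} give positive constants $C_1,C_2$ such that, for each small $x>0$ and all large $n$,
\[
n^{-C_1xn}\le\prob\big(F\le(F_*-x)n\big)\le n^{-C_2xn}.
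\]
We only have to exhibit $\Gamma$.

\begin{exam}[Bethe lattice spin glass]
Let $\Sigma=\{\pm1\}$ with the usual involution, $\Phi_1=0$ and $\Phi_2(a,b)=\beta ab$ with $\beta>0$. Then $D=2\beta$. The graph is connected with high probability. Keeping a spanning tree and averaging over the other signs gives $F_*\ge\log(2\cosh\beta)$ for the free energy, and $F_*\ge\beta$ for the ground state.

For the free energy, let $\Gamma$ consist of two vertices joined by $d$ edges whose signs are as balanced as possible. Then $F(\Gamma)/2\le\log2+\frac12\log\cosh\beta$. For the ground state, the complete graph $K_{d+1}$ with all signs negative has $F(\Gamma)/k\le\beta/2$.

Theorem~\ref{thm:tail} also shows that, on a typical graph, no choice of signs produces a lower deviation. This too was argued in \cite{PR2}.
\end{exam}

\begin{exam}[Maximum cut]
Take the trivial involution, $\Phi_1=0$ and $\Phi_2(a,b)=1_{a\ne b}$ on two colours, so $D=1$. The previous example, with all edge signs negative, gives $F_*\ge d/4+1/2$. For $\Gamma=K_{d+1}$ we have $F(\Gamma)/k\le d/4+1/4$.
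\end{exam}

\begin{exam}[Independent sets]
Take $\Sigma=\{0,1\}$ with the trivial involution, $\Phi_1(a)=a$ and $\Phi_2(a,b)=-ab$. Then $\max\cE$ is the independence number and $D=1$. Brooks' theorem gives $F_*\ge1/d$, so we may take $\Gamma=K_{d+1}$.
\end{exam}

\subsection{The Dotsenko--Franz--M\'ezard identity}

\begin{cor}
For every spin system, and every sequence $\lambda_n$ bounded away from zero with $0<\lambda_n\le D^{-1}\log n$,
\[
\lim_{n\to\infty}-\frac1{\lambda_nn}\log\E Z^{-\lambda_n}=\lim_{n\to\infty}\frac1n\E\log Z .
\]
\end{cor}

\begin{proof}
Jensen's inequality gives one bound. For the other, divide the bounded range of $F_*-n^{-1}\log Z$ into intervals $[i\eps,(i+1)\eps)$. By Theorem~\ref{thm:tail}, an interval with $i\ge1$ has probability at most $n^{-(i-1)\eps n/D}$ for large $n$. Hence every interval contributes at most $e^{-\lambda_nn(F_*-2\eps)}$ to $\E Z^{-\lambda_n}$.
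\end{proof}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} introduces the entropies we use and reduces the main results to three propositions. These are proved in Sections~\ref{sec:upper}, \ref{sec:beliefs} and~\ref{sec:plant}, and combined in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some facts regarding entropy}
We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. Besides the chain rule and Pinsker's inequality, we use the following facts and their conditional versions.
\begin{enumerate}
\item[(E1)] If $Y_1,\dots,Y_k$ are independent, then $\sum_iI(Y_i;Y')\le I(Y_1,\dots,Y_k;Y')$.
\item[(E2)] For every law $Q$, $I(Y;Y')\le\E\log\big(\prob(Y'\mid Y)/Q(Y')\big)$.
\item[(E3)] For $g\ge0$, $I(Y;Y')\ge\E\log g(Y,Y')-\E g(Y,Y^*)+1$, where $Y^*$ is an independent copy of $Y'$.
\item[(E4)] (Marton \cite{Mar}) A law $P$ on a $k$-fold product can be coupled with a product law $Q$ so that the expected number of differing coordinates is at most $\sqrt{k\KL(P\|Q)/2}$.
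\item[(E5)] $H(Y\mid Y')$ is uniformly continuous in the joint law, with a modulus that depends only on the alphabet of $Y$.
\end{enumerate}
For a pair of random variables, $\dep$ denotes the distance between their joint law and the product of their marginals. Thus $\dep^2\le I$.

\subsection{Stars and the annealed entropy}
Fix $R\ge1$. A \emph{branch} is an isomorphism class of colourings of the rooted $(d-1)$-ary tree of depth $R-1$. Let $X$ be the set of ordered pairs of branches, and let $\check x$ be the pair $x$ reversed. A colouring of $B_R$ has a \emph{star} $(x_1,\dots,x_d)\in X^d$, where $x_i$ lists the branches on the near and far sides of the $i$th edge at $o$. The star determines the colouring up to automorphism.

If $b$ is a law on stars, $\Sym(b)$ is the corresponding law on $\Sigma^{B_R}$, averaged over automorphisms and the global sign. For a process $\mu$, let $P$ and $p$ be the laws of the star and of $x_1$. The law $p$ is invariant under reversal and change of sign. Put
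\[
\ff_R(\mu)=H(P)-\tfrac d2H(p),\qquad\ff(\mu)=\inf_R\ff_R(\mu).
\]
This is the annealed entropy of \cite{Bow,BC,BS,BBS}.

A \emph{labelling} gives each half-edge a label $x_h\in X$ such that $(s_hx_h)_{h\ni v}$ is a star for each $v$. We write $\sigma_v=(x_h)_{h\ni v}$. The root colours of these stars form a colouring $c(\sigma)$. An edge $hh'$ is \emph{consistent} if $x_{h'}=\check x_h$. The stars of the views of any colouring define a labelling in which all edges are consistent. Conversely, induction on the depth shows that
\begin{equation}\label{eq:consistent}
\begin{gathered}
\text{if all edges within distance $R$ of $v$ are consistent,}\\
\text{then $(s_hx_h)_{h\ni v}$ is the star of the view of $c(\sigma)$ from $v$.}
\end{gathered}
\end{equation}

The next lemma is the usual first moment bound, with signs.

\begin{lem}\label{lem:first}
For every $\mu$, $R$ and $\eta>0$ there is $\eps>0$ such that, with probability tending to one, at most $e^{n(\ff_R(\mu)+\eta)}$ colourings satisfy $\|L_R(G,s,c)-\mu_R\|\le\eps$.
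\end{lem}

\begin{proof}
A colouring is determined by the stars $(y_h)_{h\ni v}$ of its views. By concavity of entropy, at most $e^{n(H(P)+o_\eps(1))}$ sequences of stars have an empirical law $b$ with $\|\Sym(b)-\mu_R\|\le\eps$. Such a sequence can occur only if $y_{h'}=J_e\check y_h$ on every edge $e=hh'$.

Let $\tilde p$ be the law of the class $\{\pm x\}$ under $p$. By Stirling's formula, $G$ pairs every class with its reversal with probability at most $\exp(-\frac N2(H(\tilde p)-o_\eps(1)))$. The sign $J_e$ is then forced whenever $y_h\ne-y_h$. Since $H(p)=H(\tilde p)+p(x\ne-x)\log2$, Markov's inequality finishes the proof.
\end{proof}

\subsection{Entropy given a random past}
Let $\varphi$ be a random \emph{height function} on $T$, with $\varphi(o)=0$ and independent increments of density $\frac12e^{-|t|}$ along the edges. Up to an additive constant, its law is invariant under automorphisms. For $c$ with law $\mu$, independent of $\varphi$, put
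\[
\fh_R(\mu)=H\big(c_o\ \big|\ \varphi,\ (c_u:u\in B_R,\ \varphi(u)<0)\big).
\]
This is a continuous concave function of $\mu_R$. As $R\to\infty$ it decreases to the entropy $\fh(\mu)$ defined in the same way with $T$ in place of $B_R$. Conditioning on a random past goes back to Kieffer \cite{Kie}; see also \cite{AP}. The use of a height that can be translated is related to spatial coupling \cite{GMU}.

\subsection{Outline of the proofs of the main results}
We first bound the entropy of any colouring of a graph whose edges are hard to guess. An \emph{ordered graph} $\bG$ is a graph listed as a sequence of oriented edges $(h_t,h'_t)$, $t\le N/2$, with tails $h_t$ and heads $h'_t$.

\begin{defn}
A sequence of random ordered graphs is \emph{diffuse} if, for every fixed $k$, we have $\sum_t\prob(h'_t\in\mathcal L_t)=o(n)$ uniformly over lists $\mathcal L_t$ of at most $k$ half-edges that are functions of $h_t$ and the earlier edges.
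\end{defn}

\begin{prop}\label{prop:upper}
Let $\bG$ be diffuse, let $s$ be deterministic, and let $c$ be any colouring defined on the same probability space. Then for every $R$,
\[
H(c\mid\bG)\le n\,\fh_R\big(\E L(G,s,c)\big)+o(n).
\]
\end{prop}

Next we show that a graph which carries $\mu$ also carries a system of local marginals whose Bethe entropy matches this bound.

\begin{defn}\label{def:belief}
Let $b=(b_v)$ be laws on stars of radius $R$, and let $p_h$ be the law of $s_hy_h$ when $(y_h)_{h\ni v}$ has law $b_v$. We call $b$ an \emph{$(R,\eta)$-belief system} for $\mu$ on $(G,s)$ if
\[
\Big\|\frac1n\sum_v\Sym(b_v)-\mu_R\Big\|\le\eta,\qquad\sum_{hh'\in G}\|p_{h'}-\check p_h\|\le\eta n,
\]
and
\[
\mathfrak B(b):=\frac1n\sum_vH(b_v)-\frac1{2n}\sum_hH(p_h)\ge\fh(\mu)-\eta .
\]
\end{defn}

\begin{prop}\label{prop:beliefs}
Let $\mu$ be typical, $R\ge1$ and $\eta>0$. There is a finite set $\cB$ of laws such that, along a subsequence, $(G,s)$ has an $(R,\eta)$-belief system with values in $\cB$ with probability bounded away from zero.
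\end{prop}

The main step realizes given marginals on a graph from a given rare set.

\begin{prop}\label{prop:plant}
Let $\cP$ be a finite set of laws on $X^d$, and let $\eps>0$. For all large $n$ the following holds. Let $P_v\in\cP$ have marginals $(p_h)_{h\ni v}$, let $\theta\ge0$, and let $|\cA|\ge n^{-\theta n}|\Omega_n|$. Then there are a number $\Delta\ge0$ and a random triple $(G,\bG',\sigma)$, with $G\in\cA$ and $\sigma$ of law $\bigotimes_vP_v$, such that:
\begin{enumerate}
\item[(a)] the expected number of inconsistent edges of $G'$ is at most $\E\sum_{hh'\in G}\|p_{h'}-\check p_h\|+\eps n$;
\item[(b)] $H(\sigma\mid G,\bG')\ge\sum_vH(P_v)-\frac12\sum_hH(p_h)+\Delta-\eps n$;
\item[(c)] $\E|G\setminus G'|\le\theta n+\sqrt{N\Delta}+\eps n$;
\item[(d)] $\bG'$ is diffuse, uniformly in $(P_v)$, $\theta$ and $\cA$.
\end{enumerate}
\end{prop}

Comparing (b) with Proposition~\ref{prop:upper} shows that $\Delta$ is small for a belief system, and then (c) bounds the number of rewired edges. We use this twice. With the beliefs of Proposition~\ref{prop:beliefs}, it shows that $\fh\le\ff$ for typical processes. The constant beliefs $b_v=P$ are then a belief system on \emph{every} graph, and the second application proves the theorems.

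To prove Proposition~\ref{prop:plant} we draw $\sigma$ first. We then reveal a graph from $\cA$ edge by edge, favouring consistent edges, as in planting arguments \cite{ACO}. The difficulty is that $\cA$ may impose of order $\log n$ bits of constraints on each edge. The available edges may therefore react to anything that the revealed graph says about $\sigma$. We arrange that it says nothing about individual labels, even together with a small amount of extra information. This is an information-theoretic form of the orthogonality of states used in \cite{Tal,Jag}.

\section{Entropy on Diffuse Graphs}\label{sec:upper}

We prove Proposition~\ref{prop:upper} by pinning \cite{Mon,CKPZ}, which was used in \cite{CP} to produce Bethe states of random factor graphs. Order the children in the universal cover by the numbers of the half-edges. Let $X_h$ be the label of $h$ defined by $c$, but now recording ordered colourings instead of isomorphism classes. Put $X_v=(X_h)_{h\ni v}$ and $\mathbf X=(X_h)_h$. Then $X_{h'}=\check X_h$ on each edge, and given $\bG$ the variables $\mathbf X$ and $c$ determine each other. In this section $C$ depends only on $d$, $R$ and $\Sigma$.

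Fix $\lambda>0$. Reveal the labels of independent uniform half-edges one at a time. By the chain rule, after some deterministic number of steps, at most $\lambda N$, the variable $\cG$ consisting of $\bG$ and the revealed data satisfies
\begin{equation}\label{eq:pin}
\sum_{h,h'}I(X_h;X_{h'}\mid\cG)\le CN/\lambda,\qquad H(c\mid\bG)\le H(\mathbf X\mid\cG)+C\lambda n .
\end{equation}

\begin{lem}\label{lem:bethe}
$H(\mathbf X\mid\cG)\le\sum_vH(X_v\mid\cG)-\frac12\sum_hH(X_h\mid\cG)+C\lambda n+o(n)$.
\end{lem}

\begin{proof}
Let $b_v$ and $b_h$ be the laws of $X_v$ and $X_h$ given $\cG$. Round them up coordinatewise by $\hat b=\lambda(\lfloor b/\lambda\rfloor+1)$, and let $\tau$ be the collection of all rounded vectors. Then $H(\tau)=O_\lambda(n)$. Since $\tau$ and $\bG$ are functions of $\cG$,
\[
H(\mathbf X\mid\cG)\le H(\mathbf X\mid\tau)-\sum_tI(\mathbf X;h'_t\mid\cG_t),
\]
where $\cG_t$ consists of $\tau$, $h_t$ and the earlier edges. The vector $\hat b_v$ dominates $b_v$ and has mass at most $1+C\lambda$. Hence $H(\mathbf X\mid\tau)\le\sum_vH(X_v\mid\cG)+C\lambda n$.

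Let $q_t$ be the law of $h'_t$ given $\cG_t$, and write $h=h_t$. Apply (E3) with
\[
g(\mathbf X,h^*)=1\{X_{h^*}=\check X_h\}/\hat b_h(X_h).
\]
We have $\E\log g(\mathbf X,h'_t)\ge\E H(b_h)-C\lambda$. Every $h^*$ in the support of $q_t$ satisfies $\hat b_{h^*}(\check x)=\hat b_h(x)$ for all $x$, because the true partner does. For such $h^*$,
\[
\E[g(\mathbf X,h^*)\mid\cG]\le\sum_x\frac{b_h(x)b_{h^*}(\check x)}{\hat b_h(x)}+\frac2\lambda\dep(h,h^*)\le1+\frac2\lambda\dep(h,h^*),
\]
where $\dep(h,h^*)$ refers to $(X_h,X_{h^*})$ given $\cG$. It remains to show that
\[
\sum_t\E\sum_{h^*}q_t(h^*)\dep(h_t,h^*)=o(n).
\]

By Cauchy--Schwarz and \eqref{eq:pin}, the terms with $q_t(h^*)\le1/k$ contribute at most $Cn/\sqrt{k\lambda}$. The other terms contribute at most $\sum_t\prob(q_t(h'_t)>1/k)$. Let $q_t^0$ be defined like $q_t$ but without $\tau$. By diffuseness, $\sum_t\prob(q^0_t(h'_t)>k^{-2})=o(n)$. The variables $\log(q_t/q^0_t)(h'_t)$ have total mean at most $H(\tau)$, and the negative part of each has mean at most one. So the expected number of them exceeding $\log k$ is $O_\lambda(n/\log k)$. Let $k\to\infty$ after $n\to\infty$.
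\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix the value of $\cG$, and put an independent height function on the universal cover. For $h\ni v$, let $E_h$ be the union of the two branches recorded by $X_h$, and let $T_h$ be the far one. The $R$-ball around $v$ contains $E_h$, and it is the disjoint union of $\{v\}$ and the sets $T_h$, $h\ni v$.

Expand $H(X_v)$ by the chain rule in order of increasing height. For $u\in T_h$, bound the term of $u$ by conditioning only on the lower vertices of $E_h$. For an edge $hh'$, the resulting terms over $T_h$ and $T_{h'}$ add up, on average over the heights, to $H(X_h)$. Therefore $\sum_vH(X_v)-\frac12\sum_hH(X_h)$ is at most the sum over $v$ of the entropy of $c_v$ given the lower vertices of its ball.

Average over $\cG$. By concavity this last sum is at most $n\fh_R(\E L)$. Now use \eqref{eq:pin} and Lemma~\ref{lem:bethe}, and let $\lambda\to0$.
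\end{proof}

\section{Belief Systems on Typical Graphs}\label{sec:beliefs}

Let $c$ have law $\mu$, with star $\sigma_o=(x_1,\dots,x_d)$. Let $\cF_t$ be generated by $\varphi$ and the colours on $\{\varphi<t\}$. Put $f(t)=H(\sigma_o\mid\cF_t)$ and $g(t)=H(x_1\mid\cF_t)$. Both functions are non-increasing and vanish at $+\infty$.

\begin{lem}\label{lem:remote}
$f(-\infty)-\frac d2g(-\infty)\ge\fh(\mu)$.
\end{lem}

\begin{proof}
Let $T_1,\dots,T_d$ be the components of $T\setminus\{o\}$, and fix $a>0$. Let $i(t)$ be the mutual information, given $\cF_t$, between $x_1$ and the colours on $T_1\cap\{t\le\varphi<t+a\}$. Define $i'(t)$ in the same way with $T\setminus T_1$ in place of $T_1$. Exchanging the endpoints of the first edge and translating $t$ shows that $\int i=\int i'$.

Raising the threshold on $T_k$ by $a$ has the same effect as lowering the increment on the $k$th edge by $a$. This changes the density of that increment by a factor in $[e^{-a},e^a]$. Hence it changes any conditional entropy or mutual information by at most such a factor.

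Raise the threshold from $t$ to $t+a$ first on $T_1$ and then on its complement. This gives
\[
g(t)-g(t+a)\le i(t)+e^ai'(t).
\]
Next raise it successively on $T_1,\dots,T_d$, and finally at $o$. Since $x_k$ is a function of $\sigma_o$, the $k$th step lowers the entropy of $\sigma_o$ by at least $e^{-da}i(t)$. If $-a<t\le0$, the last step lowers it by at least
\[
H\big(c_o\mid\varphi,\ (c_u:u\ne o,\ \varphi(u)<a)\big)\ge e^{-da}\fh(\mu).
\]
Integrating over $t$, we obtain
\[
a\,g(-\infty)\le2e^a\int i,\qquad a\,f(-\infty)\ge e^{-da}\Big(d\int i+a\fh(\mu)\Big).
\]
Eliminate $\int i$ and let $a\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:beliefs}]
For $v\in T$, let $b_v^{t,r}$ be the law of the star at $v$, given $\varphi$ and the colours of those $u$ within distance $r$ of $v$ that have $\varphi(u)<\varphi(v)+t$. On conditioning events of probability zero, set it equal to $P$. This is a local rule which commutes with automorphisms and with the global sign, and its mean is $P$.

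Fix $\varphi$, and let $r\to\infty$ and then $t\to-\infty$. By martingale convergence, $b_v^{t,r}$ tends to the law of the star given $\bigcap_t\cF_t$. This $\sigma$-field does not depend on $v$, so the limits at adjacent vertices give the same law to their common edge. By Lemma~\ref{lem:remote}, we can therefore choose $t$ and $r$ so that the three conditions of Definition~\ref{def:belief} hold on $T$ in expectation, per vertex, with $\eta/4$ in place of $\eta$.

Now fix a small $\eps>0$. Along a subsequence, with probability bounded away from zero, $(G,s)$ has a colouring with $\|L_{r+1}-\mu_{r+1}\|\le\eps$, and all but $\eps n$ of its $(r+1)$-balls are trees. Put independent height increments on the edges of $G$, and apply the rule to the view from each vertex. The three averages in Definition~\ref{def:belief} have means within $O(\eps)$ of their values on $T$, and variances $O(1/n)$. So some choice of increments gives an $(R,\eta/2)$-belief system. Round its values to a fine finite net $\cB$.
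\end{proof}

\section{Planting Labels in a Rare Set of Graphs}\label{sec:plant}

This section proves Proposition~\ref{prop:plant}. Fix a small $\delta>0$ and set
\[
\omega=\delta^3,\qquad j_*=\lceil\omega^{-2}\log(1/\delta)\rceil,\qquad K=\lceil(\log n)^2\rceil .
\]
The construction has $j_*$ rounds. Round $j$ has parameters $\Lambda=\Lambda_j\ge1$, $\ell=\ell_j\le1/2$ and $\gamma=\ell^{1/4}$. They will be chosen in the order $\Lambda_1,\ell_1,\Lambda_2,\ell_2,\dots$, independently of $n$.

Constants $C_0$ depend only on $d$, $X$ and $\cP$. Constants $C$ may also depend on $\delta$, but not on any $\Lambda_j$ or $\ell_j$. Terms $o(n)$ refer to $n\to\infty$ with all parameters fixed, and are uniform in $(P_v)$, $\theta$ and $\cA$.

\subsection{The edge kernels}
For marginals $p,p'$ of laws in $\cP$, let $\rho$ be a coupling with $\rho(x'\ne\check x)=\|p'-\check p\|$. Write $I(\rho)$ for its mutual information, so that $I(\rho)\le\frac12(H(p)+H(p'))$.

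Let $\cM$ be a finite set of laws on $X$ containing the point masses, such that every law is within $\delta$ of an element of $\cM$ with no larger support. For each marginal $p$, fix a finite $\delta$-net $\mathcal N_p$ in the set of laws on $\cM$ with barycentre exactly $p$. Each $\alpha\in\mathcal N_p$ defines a law $\pi(a,x)=\alpha(a)a(x)$ on pairs $y=(a,x)\in\cM\times X$. Its second marginal is $p$.

A \emph{class} is a pair $k=(\alpha,\alpha')\in\mathcal N_p\times\mathcal N_{p'}$. For $y,y'$ in the supports of $\pi,\pi'$, define
\begin{gather*}
\psi(x,x')=\frac{\rho(x,x')}{p(x)p'(x')},\qquad z(a,a')=\sum_{x,x'}a(x)a'(x')\psi(x,x'),\qquad g=(1-\delta)\min(1,1/z),\\
r(y)=\sum_{y'}\pi'(y')(1-g)\psi,\qquad\bar r(a)=\sum_xa(x)r(a,x).
\end{gather*}
Define $r'$ and $\bar r'$ symmetrically. Since $\sum_{y'}\pi'(y')\psi=1$, we have $\delta\le r\le1$ and $\bar r(a)=\sum_{a'}\alpha'(a')(1-gz)$. The \emph{kernel} of the class is $w=w^++w^-$, where
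\[
w^+=g\psi,\qquad w^-=(1-gz)\frac{r(y)r'(y')}{\bar r(a)\bar r'(a')} .
\]
Then $\delta^3\le w\le C$. Direct summation gives
\begin{gather}
\sum_{x,x'}a(x)a'(x')w^+=gz,\qquad\sum_{x,x'}a(x)a'(x')w^-=1-gz,\label{eq:K1}\\
\sum_{y'}\pi'(y')w^+=1-r(y),\qquad\sum_{y'}\pi'(y')w^-=r(y),\label{eq:K2}
\end{gather}
and \eqref{eq:K2} also holds with the two variables exchanged. Thus $w$ has mean one given $(a,a')$, given $y$, and given $y'$.

Let $\Delta_k=\sum\alpha\alpha'\,z\log z$. This is a relative entropy, so $\Delta_k\ge0$. By Pinsker's inequality and a direct computation,
\begin{equation}\label{eq:K3}
\sum\alpha\alpha'(1-gz)\le\delta+\sqrt{\Delta_k},\qquad\sum\pi\pi'\psi\log(\psi/z)=I(\rho)-\Delta_k .
\end{equation}

\subsection{Exploring the set $\cA$}
We determine $G$ by successive declarations. Let $\cA'\subset\cA$ be the set of graphs compatible with the declarations so far. A half-edge is \emph{free} if its partner has not been declared. Let $q(h,h')$ be the fraction of graphs in $\cA'$ that contain $hh'$. There are three operations.

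\emph{Cleaning.} While some pair of free half-edges has $q(h,h')>1/K$, \emph{query} the first such pair: declare it an edge with probability $q(h,h')$, and a non-edge otherwise. Afterwards $q$ is a symmetric doubly stochastic matrix on the free half-edges, with entries at most $1/K$.

\emph{Restriction to $W\subset\cH$.} Draw a uniform graph from $\cA'$, and declare only the set $V$ of free half-edges in $W$ whose partners in that graph lie in $W$.

\emph{Edge step.} Given a set $\cF$ of free half-edges that is matched within itself by every graph in $\cA'$, declare an oriented edge $(h,h')$ in $\cF$. Its conditional probability will lie within a factor $C$ of $q(h,h')/|\cF|$. The step is \emph{untilted} if it equals $q(h,h')/|\cF|$.

We perform one restriction in each round, and at the end $\cA'=\{G\}$.

\begin{lem}\label{lem:queries}
The expected number of edges declared by queries is at most $\theta n+o(n)$.
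\end{lem}

\begin{proof}
The decrements of $\log|\cA'|$ add up to $\log|\cA|\ge(N/2-\theta n)\log n-O(n)$. A query has expected decrement at most $q(1+\log K)$, and it declares an edge with probability $q$. So queries contribute $O(n\log K)$ in total. A restriction contributes at most $N\log2$. In an edge step, $\prob(q(h,h')\le t/N)\le Ct$ for all $t$, so the expected decrement is at most $\log n+C$. Hence the expected number of edge steps is at least $N/2-\theta n-o(n)$.
\end{proof}

\subsection{Description of a round}
Draw $\sigma$ from $\bigotimes_vP_v$. There are two observers, a weak one and a strong one. We write $\sA$ and $\sS$ for the data given to them so far. All declarations are given to $\sA$, and everything given to $\sA$ is also given to $\sS$. All random choices use fresh randomness. A \emph{window} is a random subset of $\cH$ containing each half-edge independently with probability $\omega$.

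\smallskip
\emph{Step 1: learning.} As long as a fresh window $W$ satisfies
\[
\sum_hI(x_h;W,x_W\mid\sS)>\delta^2N,
\]
draw one and give $(W,x_W)$ to $\sS$. This is a condition on the joint law, not on the outcome. Each repetition lowers $\sum_hH(x_h\mid\sS)$ by $\delta^2N$. So over all rounds there are at most $C_0\delta^{-2}$ repetitions, and they give at most $C_0\delta N$ information about $\sigma$.

\smallskip
\emph{Step 2: beliefs.} Let $a^0_h$ be the law of $x_h$ given $\sS$, and let $a^1_h\in\cM$ be its rounding. Among finite-valued variables $\sZ$ generated from $(a^1,\sA)$, choose one that maximizes, to within $1$,
\begin{equation}\label{eq:closure}
\sum_hI(a^1_h;\sZ\mid\sA)-\Lambda I(a^1;\sZ\mid\sA).
\end{equation}
Then $I(a^1;\sZ\mid\sA)\le CN/\Lambda$. Give $\sZ$ to $\sA$. (Compare the decompositions of measures in \cite{Aus}.)

Let $\alpha^1_h$ be the law of $a^1_h$ given the enlarged $\sA$, and let $\alpha_h$ be a closest element of $\mathcal N_{p_h}$. Independently for each $h$, draw $a_h$ from $(a^1_h,\sA)$ by a maximal coupling of $\alpha^1_h$ with $\alpha_h$. Give $(a_h)$ to $\sS$. Let $\pi_h$ be the law associated with $\alpha_h$.

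\smallskip
\emph{Step 3: virtual labels.} Clean. Draw a window $W$ and give it to $\sA$. Conditionally on $\sS$, couple $\sigma$ with labels $(\tilde x_h)_{h\in W}$ of law $\bigotimes a_h$, minimizing the expected number of $h\in W$ with $\tilde x_h\ne x_h$. Restrict to $W$, obtaining $V$. Put $y_h=(a_h,\tilde x_h)$ for $h\in V$.

Write $\sA_*$ and $\sS_*$ for the data at this point. Given $\sA_*$, the variable $y_h$ has law $\pi_h$. Given $\sS_*$, the $\tilde x_h$ are independent with laws $a_h$.

\smallskip
\emph{Step 4: a probe.} Let $U\subset[n]$ contain each vertex independently with probability $\ell$, and let $Y=(U,\sigma_U)$. Neither observer is given $Y$. Note that $H(Y)\le Cn\ell\log(1/\ell)$.

\smallskip
\emph{Step 5: edges.} Start with two vectors $u=\hat u=0$ in $[0,1]^V$. For $t=1,2,\dots$ do the following.
\begin{enumerate}
\item[(i)] Clean, and let $\cF$ be the set of free half-edges in $V$. If $|\cF|<\delta N/j_*$, match $\cF$ by untilted steps and go to Step 6. Otherwise call $t$ \emph{regular}.
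\item[(ii)] Let $\zeta_h$ be the distance between $\pi_h$ and the law of $y_h$ given $(\sA,Y)$. Set $u_h=1$ if $\zeta_h>\gamma$, set $u_h=0$ if $\zeta_h<\gamma/2$, and otherwise leave $u_h$ unchanged.

While some $h\in\cF$ has $|(qu)_h-(q\hat u)_h|>\gamma$, take the first one. Send $\sA$ a \emph{message} consisting of $t$, $h$ and the sign $\pm$ of $(qu)_h-(q\hat u)_h$. Then replace $\hat u$ by the projection of $\hat u\pm\gamma Kq(h,\cdot)$ onto $[0,1]^V$.

Write $\sA_t$ for the weak observer's data after this loop. Call $h\in\cF$ \emph{active} if $(q\hat u)_h\le2\gamma$, and call a pair active if both its members are.
\item[(iii)] For an active pair, let $w_{hh'}$ be the kernel of the class $(\alpha_h,\alpha_{h'})$. For other pairs, let $w_{hh'}=1$. Declare $(h,h')$ with conditional probability
\[
\frac{q(h,h')\,w_{hh'}(y_h,y_{h'})}{|\cF|\,M_t},\qquad M_t=\frac1{|\cF|}\sum_{h,h'\in\cF}q(h,h')\,w_{hh'}(y_h,y_{h'}).
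\]
If the pair is active, \emph{accept} it with probability $w^+/w$ and \emph{reject} it otherwise. Give this outcome to $\sS$ only. Accepted edges are put in $G'$.
\item[(iv)] With probability $K^{-1/2}$, give $\sA$ a uniform $h\in\cH$ and, if $h\in V$, the value $y_h$. We call this a \emph{pin}.
\end{enumerate}
For non-regular $t$, let $\sA_t$ be the data at the end of Step 5. All other quantities indexed by a non-regular $t$ count as zero in the sums and expectations below.

\smallskip
\emph{Step 6: rematching.} Let $n_k$ be the number of active edges of class $k$ declared in this round. Consider the tails and heads of the rejected edges of class $k$. The \emph{table} of a bijection from these tails to these heads counts its pairs with each value of $(y,y')$. Among the possible tables, choose one closest to $n_k(1-g)\psi\pi\pi'$. Draw a uniform bijection with this table, and put its edges in $G'$. Give the table and the bijection to $\sS$.

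\subsection{The free labels keep their law}
Let $\dep_t(h,h')$ and $\dep^Y_t(h,h')$ refer to $(y_h,y_{h'})$ given $\sA_t$ and given $(\sA_t,Y)$, respectively. Put
\[
\eps_t=\frac1{KN}\sum_{h,h'\in V}\big(\dep_t(h,h')^2+\dep_t^Y(h,h')^2\big).
\]

\begin{lem}\label{lem:side}
The list of all messages has entropy $o(n)$, and the pins carry $o(n)$ entropy given their times and locations. Moreover $\sum_t\E\eps_t^{1/4}=o(n)$.
\end{lem}

\begin{proof}
Messages are functions of $(\sA,Y)$, so they do not change $\zeta_h$. The law of $y_h$ given $(\sA_t,Y)$ is a bounded martingale, and it moves by at least $\gamma/2$ between consecutive changes of $u_h$. By orthogonality of its increments, $u_h$ changes at most $C\gamma^{-2}$ times in expectation.

We now use a standard mistake bound, as in \cite{HR}. A change of $u_h$ raises $\|u-\hat u\|_2^2$ by at most $1$. Since $\|q(h,\cdot)\|_2^2\le1/K$, a message lowers it by at least $\gamma^2K$. So the expected number of messages is at most $CN/(\gamma^4K)$. Each message has $O(\log n)$ bits, and the first claim follows. The pins carry at most $CNK^{-1/2}$ entropy.

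For fixed $h$, the information about $y_h$ given by all the pins is at most $C$. This holds with or without conditioning on $Y$. Hence
\[
\frac{K^{-1/2}}N\sum_t\sum_{h'}\E\big(\dep_t(h,h')^2+\dep_t^Y(h,h')^2\big)\le C .
\]
Summing over $h$ gives $\sum_t\E\eps_t\le CNK^{-1/2}$. There are at most $N$ steps, so Jensen's inequality gives the last claim.
\end{proof}

We write $\langle\chi,\nu\rangle$ for the integral of $\chi$ against $\nu$.

\begin{lem}\label{lem:conc}
Let $\chi_{hh'}$ be $\sA_t$-measurable functions of $(y,y')$ bounded by $C$, and let $b_h$ be the law of $y_h$ given $\sA_t$. Then
\[
\E\Big|\frac1{|\cF|}\sum_{h,h'\in\cF}q(h,h')\big(\chi_{hh'}(y_h,y_{h'})-\langle\chi_{hh'},b_h\otimes b_{h'}\rangle\big)\Big|\le C\,\E\eps_t^{1/4}.
\]
\end{lem}

\begin{proof}
Replace $y_h$ and then $y_{h'}$ by its law. For fixed $h'$ and $y'$, the conditional variance of $\sum_hq(h,h')\chi_{hh'}(y_h,y')$ is at most $C\sum_{h,h''}q(h,h')q(h'',h')\dep_t(h,h'')$. The matrix $q^2$ is doubly stochastic with entries at most $1/K$, and $|\cF|\ge N/C$. By Cauchy--Schwarz, the average of these variances over $h'$ is at most $C\eps_t^{1/2}$. Summing over the finitely many $y'$ bounds the error of the first replacement. The second is treated in the same way.
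\end{proof}

Let $\Xi=(\sS_*,\tilde x_V)$. Let $Q_t$ be the law of $\Xi$ given $\sA_*$, multiplied by $\prod w_{hh'}(y_h,y_{h'})$ over the edges declared in (iii) before time $t$. By \eqref{eq:K1}, $Q_t$ is a probability measure under which $\sS_*$ keeps its law. Under $Q_t$ and given $\sS_*$, the $\tilde x_h$ with $h\in\cF$ are independent with laws $a_h$. Put
\[
D_t=\E\KL\big(\mathrm{law}(\Xi\mid\sA_t)\,\|\,Q_t\big).
\]

\begin{lem}\label{lem:knowledge}
Let $\sO=(\sA_t,Y')$, where $Y'$ is either constant or equal to $Y$. Let $b_h$ be the law of $y_h$ given $\sO$, and let $b^\circ_h(a,x)=\prob(a_h=a\mid\sO)\,a(x)$. Then
\[
\E\sum_{h\in\cF}\|b_h-b_h^\circ\|^2\le D_t+H(Y'),\qquad\E\sum_{h\in\cF}\|b_h-\pi_h\|^2\le2\Lambda\big(D_t+H(Y')\big)+1 .
\]
\end{lem}

\begin{proof}
We have $\E\KL(\mathrm{law}(\Xi\mid\sO)\|Q_t)\le D_t+H(Y')$. By the chain rule and the product structure of $Q_t$, the left side is at least
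\[
I(\sS_*;\sO\mid\sA_*)+\E\sum_{h\in\cF}\KL\big(\mathrm{law}(\tilde x_h\mid\sS_*,\sO)\,\|\,a_h\big).
\]
The first claim follows from Pinsker's inequality and convexity.

Let $\sA'$ be the weak observer's data just after receiving $\sZ$. For any $\sZ'$, comparing $\sZ$ with $(\sZ,\sZ')$ in \eqref{eq:closure} gives
\[
\sum_hI(a^1_h;\sZ'\mid\sA')\le\Lambda I(a^1;\sZ'\mid\sA')+1 .
\]
The $a_h$ were drawn independently from the $a^1_h$. So (E1) gives
\[
\sum_hI(a_h;\sZ'\mid a^1_h,\sA')\le I(a;\sZ'\mid a^1,\sA').
\]
Add these inequalities with $\sZ'=\sO$. Since $\sA_*$ is independent of $(a^1,a)$ given $\sA'$, we obtain
\[
\sum_hI(a_h;\sO\mid\sA_*)\le\Lambda I(\sS_*;\sO\mid\sA_*)+1 .
\]
By Pinsker's inequality, the left side is at least $2\E\sum_{h\in\cF}\|b^\circ_h-\pi_h\|^2$. The second claim follows from the triangle inequality.
\end{proof}

\begin{lem}\label{lem:gronwall}
We have $\max_tD_t=o(n)$ and $\sum_t\E|M_t-1|=o(n)$.
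\end{lem}

\begin{proof}
Let $b_h$ be the law of $y_h$ given $\sA_t$. By \eqref{eq:K2},
\[
\langle w_{hh'}-1,b_h\otimes b_{h'}\rangle=\langle w_{hh'}-1,(b_h-\pi_h)\otimes(b_{h'}-\pi_{h'})\rangle .
\]
Since $q$ is doubly stochastic, Lemmas~\ref{lem:conc} and~\ref{lem:knowledge} give
\begin{equation}\label{eq:M}
\E|M_t-1|\le C\,\E\eps_t^{1/4}+C\Lambda(D_t+1)/N .
\end{equation}

When an edge $e$ is declared in (iii), the conditional law of $\Xi$ is multiplied by $w_e/(M_t\kappa_e)$, where $\kappa_e=\E[w_e/M_t\mid\sA_t]$. At the same time $Q_t$ is multiplied by $w_e$. The mean of $\log\kappa_e$ is a relative entropy, hence non-negative. So the edge raises $D_t$ by at most $-\E\log M_t\le C\,\E|M_t-1|$.

Cleaning and untilted steps do not change $D_t$. Messages and pins raise it by $o(n)$ in total, by Lemma~\ref{lem:side}. Thus
\[
D_t\le o(n)+\frac{C\Lambda}N\sum_{t'<t}D_{t'} .
\]
Gronwall's inequality gives the first claim, and \eqref{eq:M} gives the second.
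\end{proof}

Let $n_k^+(y,y')$ and $n_k^-(y,y')$ count the accepted and rejected edges of class $k$ with values $(y,y')$.

\begin{lem}\label{lem:counts}
$\E\big|n_k^\pm(y,y')-n_k\pi(y)\pi'(y')w^\pm(y,y')\big|=o(n)$.
\end{lem}

\begin{proof}
The difference is a sum of bounded increments. Given the entire past, the increment at time $t$ has mean $(M_t|\cF|)^{-1}\sum q(h,h')\chi_{hh'}(y_h,y_{h'})$. Here $\chi_{hh'}=0$ unless the pair is active of class $k$, in which case
\[
\chi_{hh'}=w^\pm(y,y')\big(1_{(y,y')}-\pi(y)\pi'(y')\,w\big).
\]
We have $\langle\chi_{hh'},\pi_h\otimes\pi_{h'}\rangle=0$. By Lemmas~\ref{lem:side}--\ref{lem:gronwall}, the conditional means therefore add up to $o(n)$ in $L^1$. The martingale part is $O(\sqrt n)$ in $L^2$.
\end{proof}

\subsection{Orthogonality}
We first show that the edges reveal very little about the probe.

\begin{lem}\label{lem:leak}
Let $\sA$ be the weak observer's data at the end of the round. Then
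\[
I(Y;\sA)\le I(Y;\sA_*)+C\gamma H(Y)+o(n).
\]
The expected number of inactive edges declared in \textup{(iii)} is at most $C\Lambda\gamma^{-3}H(Y)+o(n)$.
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:knowledge} with $Y'=Y$. Then $\zeta_h=\|b_h-\pi_h\|$, and we put $\xi_h=\|b_h-b^\circ_h\|$. Note that $\|b^\circ_h-\pi_h\|\le\zeta_h$. By \eqref{eq:K1}, $\langle w_{hh'}-1,b^\circ_h\otimes b^\circ_{h'}\rangle=0$. Together with \eqref{eq:K2} this gives
\[
\langle w_{hh'}-1,b_h\otimes b_{h'}\rangle=\big\langle w_{hh'}-1,\ (b_h-b^\circ_h)\otimes(b_{h'}-\pi_{h'})+(b^\circ_h-\pi_h)\otimes(b_{h'}-b^\circ_{h'})\big\rangle .
\]
This is bounded in absolute value by $C(\xi_h\zeta_{h'}+\zeta_h\xi_{h'})$, and it vanishes for inactive pairs. If $h$ is active, then $(qu)_h\le3\gamma$, and hence $\sum_{h'}q(h,h')\zeta_{h'}^2\le4\gamma$.

Let $e_t$ be the edge declared at a regular time $t$. Apply (E2) with the untilted law, and bound relative entropy by the $\chi^2$ divergence. We get
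\begin{align*}
I(Y;e_t\mid\sA_t)&\le\E\frac1{|\cF|}\sum_{h,h'\in\cF}q(h,h')\big(\E[w_{hh'}/M_t\mid\sA_t,Y]-1\big)^2\\
&\le\frac{C\gamma}N\E\sum_{h\in\cF}\xi_h^2+C\,\E\eps_t+C\,\E|M_t-1| .
\end{align*}
By Lemmas~\ref{lem:side}, \ref{lem:knowledge} and~\ref{lem:gronwall}, the sum over $t$ is at most $C\gamma H(Y)+o(n)$. Messages and pins add $o(n)$, and the other declarations add nothing.

Finally, an inactive $h$ has $(qu)_h>\gamma$. So the number of inactive half-edges is at most $\gamma^{-1}\sum_{h\in\cF}u_h\le4\gamma^{-3}\sum_{h\in\cF}\zeta_h^2$. Each of them belongs to $e_t$ with probability at most $C/N$. Apply Lemmas~\ref{lem:knowledge} and~\ref{lem:gronwall} again.
\end{proof}

Put $\ell_0=1$. With $C$ large, choose $\Lambda=\Lambda_j$ large and then $\ell=\ell_j$ small, so that
\begin{equation}\label{eq:param}
\frac C{\ell_{j-1}}\Big(\frac1\Lambda+\ell\log\frac1\ell\Big)\le\frac{\delta^2}{2j_*},\qquad C\Lambda\ell^{1/4}\log\frac1\ell\le\frac{\delta^2}{2j_*}.
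\end{equation}
Then the expected number of inactive edges over all rounds is at most $\delta^2n+o(n)$.

\begin{lem}[Orthogonality]\label{lem:orth}
Let $\sA^j$ be the weak observer's data after round $j$. Uniformly over all variables $\sZ'$ defined jointly with $(\sigma,\sA^j)$,
\begin{equation}\label{eq:orth}
\sum_vI(\sigma_v;\sA^j,\sZ')\le\frac{j\delta^2}{j_*}\,n+\frac1{\ell_j}I(\sigma;\sZ'\mid\sA^j)+o(n).
\end{equation}
Moreover, in round $j$ we have $\sum_vI(\sigma_v;\sA_*,Y)\le(j-\frac12)\delta^2n/j_*+o(n)$.
\end{lem}

\begin{proof}
For $j=0$, \eqref{eq:orth} is (E1). Assume it for $j-1$. In round $j$,
\[
I(\sigma;\sA_*,Y\mid\sA^{j-1})\le CN/\Lambda+H(Y),
\]
so \eqref{eq:param} gives the second assertion.

Let $Y_v=\sigma_v$ if $v\in U$, and let $Y_v$ be a blank symbol otherwise. The $Y_v$ are independent and encode $Y$. Since $U$ is independent of $(\sigma,\sA_*)$,
\[
I(Y;\sA_*)\le\sum_vI(Y_v;\sA_*,Y_{<v})=\ell\sum_vI(\sigma_v;\sA_*,Y_{<v})\le\ell\sum_vI(\sigma_v;\sA_*,Y).
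\]
Lemma~\ref{lem:leak} and \eqref{eq:param} now give $I(Y;\sA^j)\le\ell j\delta^2n/j_*+o(n)$.

Realize $\sZ'$ so that it is independent of $U$ given $(\sigma,\sA^j)$, and put $\sO=(\sA^j,\sZ')$. The set $U$ affects the round only through the messages, so $I(U;\sigma,\sO)=o(n)$. By (E1) and Pinsker's inequality, conditioning on $v\in U$ changes the law of $(\sigma_v,\sO)$ by $o(1)$, on average over $v$. Hence, by (E5) and (E1),
\[
\ell\sum_vI(\sigma_v;\sO)-o(n)\le\sum_vI(Y_v;\sO)\le I(Y;\sO)\le I(Y;\sA^j)+I(\sigma;\sZ'\mid\sA^j).
\]
Dividing by $\ell$ proves \eqref{eq:orth}.
\end{proof}

\begin{lem}\label{lem:virtual}
Summed over all rounds, the expected number of $h\in V$ with $\tilde x_h\ne x_h$ is at most $C_0\delta\log(1/\delta)N+o(n)$.
\end{lem}

\begin{proof}
Consider one round. The barycentre $p^1_h$ of $\alpha^1_h$ is within $\delta$ of the law of $x_h$ given $\sA$ in Step 2. So Lemma~\ref{lem:orth} and Pinsker's inequality give $\sum_h\E\|p^1_h-p_h\|\le C_0\delta N+o(n)$.

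Put $\kappa=\max_x(1-p_h(x)/p^1_h(x))_+$. The support of $p^1_h$ lies in that of $p_h$, so $\kappa\le C_0\|p^1_h-p_h\|$. Adding point masses of total weight $\kappa$ to $(1-\kappa)\alpha^1_h$ produces a law with barycentre $p_h$. Therefore $\|\alpha_h-\alpha^1_h\|\le\kappa+\delta$, and
\[
\sum_h\E\|a_h-a^0_h\|\le C_0\delta N+o(n).
\]

Between the end of Step 1 and the coupling in Step 3, $\sS$ learns nothing about $\sigma$. By the chain rule, the expected relative entropy of the law of $x_W$ given $\sS$ with respect to $\bigotimes a^0_h$ is at most $\omega\delta^2N$. By (E4) and the last display, the expected number of disagreements in $W$ is at most $C_0\omega\delta N+o(n)$.

Given everything before the restriction, a free $h\in W$ lies in $V$ with probability $\sum_{h'\in W}q(h,h')$. As a function of the window, this sum has mean $\omega$ and variance at most $1/K$. So the expected number of disagreements in $V$ is at most $C_0\omega^2\delta N+o(n)$. Sum over the $j_*$ rounds.
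\end{proof}

\subsection{Proof of Proposition~\ref{prop:plant}}
After the last round, declare the rest of $G$ by untilted steps. Let $E_0$ be the set of edges of $G$ that were neither accepted nor rejected. The weak observer knows $E_0$.

In each round, a half-edge that is free at the restriction enters $V$ with probability $\omega^2$. So in expectation at most $\delta N$ half-edges are free after the last round. At most $\delta N$ are matched by the untilted steps in (i). With Lemma~\ref{lem:queries} and the bound on inactive edges, this gives
\begin{equation}\label{eq:E0}
\E|E_0|\le\theta n+C_0\delta N+o(n).
\end{equation}

Group the edges of $E_0$ by their pair of marginals $(p,p')$. Let $n_{pp'}$ be the size of a group. Apply \eqref{eq:orth} with $\sZ'$ consisting of the final declarations and the counts of true labels among the tails and the heads of each group. These counts have entropy $O(\log n)$. It follows that they differ from $n_{pp'}p$ and $n_{pp'}p'$ by at most $C_0\delta N+o(n)$ in expectation.

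Rematch each group as in Step 6, now using the true labels and a table closest to $n_{pp'}\rho$. The expected error in the table is at most $C_0\delta N+o(n)$. Give the tables and bijections to $\sS$. This completes $G'$. Order its edges by time of creation, and within one rematching by their tails. Both $G$ and $\bG'$ are functions of the final $\sS$. Set
\[
\Delta=\E\sum_{\text{rounds}}\sum_kn_k\Delta_k .
\]
Below, $o_\delta(1)$ denotes a quantity that tends to zero with $\delta$ and is independent of the other parameters.

\emph{Proof of} (a). By Lemma~\ref{lem:counts} and \eqref{eq:K2}, the rejected tails and heads of class $k$ have counts $n_k\pi r$ and $n_k\pi'r'$, up to $o(n)$ in expectation. These are the margins of $n_k(1-g)\psi\pi\pi'$. So the table chosen in Step 6 is within $o(n)$ of its target.

The accepted and rematched edges of class $k$ together then have table $n_k\psi\pi\pi'+o(n)$. Their virtual labels thus have table $n_k\rho+o(n)$. Now (a) follows from Lemma~\ref{lem:virtual} and the estimate for $E_0$.

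\emph{Proof of} (b). We bound the information that $\sS$ receives about $\sigma$. Step 1 contributes at most $C_0\delta N$. Steps 2--4, cleaning and untilted steps contribute nothing. Messages, pins and tables contribute $o(n)$. For the other items, we bound the information about all hidden variables of the round, including $\sigma$, using (E2).

For an edge in (iii) together with its outcome, take as reference law $q(h,h')/|\cF|$ multiplied by $gz$, $1-gz$ or $1$, according as the edge is accepted, rejected or inactive. The strong observer can compute this law. The logarithm of the likelihood ratio is $-\log M_t$ plus, respectively,
\[
\log\frac\psi z,\qquad\log\frac{rr'}{\bar r\bar r'},\qquad0 .
\]
The terms $-\log M_t$ add up to $o(n)$, by Lemma~\ref{lem:gronwall}. By Lemma~\ref{lem:counts} and \eqref{eq:K2}, the edges of class $k$ contribute, up to $o(n)$, the expectation of
\begin{equation}\label{eq:info1}
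n_k\Big(\sum\pi\pi'g\psi\log\frac\psi z+\Theta_k\Big),\qquad\Theta_k=\sum\pi r\log\frac r{\bar r}+\sum\pi'r'\log\frac{r'}{\bar r'} .
\end{equation}

For a bijection in Step 6, take as reference the uniform law on bijections with the same table of $(a,a')$. By Stirling's formula, the number of bijections with a given table of total mass $m$ and mutual information $I$ is $m!\,e^{-mI+O(\log n)}$. So the logarithm of the likelihood ratio is $m(I(y;y')-I(a;a'))+O(\log n)$. The target table $n_k(1-g)\psi\pi\pi'$ has $(a,a')$-table $n_k(1-g)z\alpha\alpha'$, whose margins are $n_k\alpha\bar r$ and $n_k\alpha'\bar r'$. By continuity, the bijection contributes, up to $o(n)$, the expectation of
\begin{equation}\label{eq:info2}
n_k\Big(\sum\pi\pi'(1-g)\psi\log\frac\psi z-\Theta_k\Big).
\end{equation}
By \eqref{eq:K3}, the sum of \eqref{eq:info1} and \eqref{eq:info2} is $n_k(I(\rho)-\Delta_k)$.

In the same way, with the uniform law on all bijections as reference, the rematching of $E_0$ contributes at most $\E\sum n_{pp'}I(\rho)+o_\delta(1)n+o(n)$. Every edge of $G$ has now been counted once. The total information is therefore at most $\frac12\sum_hH(p_h)-\Delta+o_\delta(1)n+o(n)$, which proves (b).

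\emph{Proof of} (c). By Lemma~\ref{lem:counts}, \eqref{eq:K1}, \eqref{eq:K3} and Cauchy--Schwarz, the expected number of rejected edges is at most $\delta N+\sqrt{N\Delta}+o(n)$. Add \eqref{eq:E0}.

\emph{Proof of} (d). Consider lists of size at most $k$. In (iii), given the entire past and the tail, each head has probability at most $C/K$. So accepted edges contribute at most $CkN/K$. In a rematching, condition on the labels, the table, the earlier edges and the label of the next head. That head is then uniform among the remaining heads with this label. Each label therefore contributes at most $k\sum_{i\le N}1/i$, and the numbers of labels and of rematchings are bounded. The total is $o(n)$.

Choosing $\delta$ small in terms of $\eps$ completes the proof.\qed

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{From beliefs to colourings}

\begin{lem}\label{lem:transfer}
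Let $\mu$ be a process, $R_0\ge1$ and $\eps>0$. There are $R\ge R_0$ and $0<\eta\le\eps$ such that, for every finite $\cB$ and all large $n$, the following holds. Let $|\cA|\ge n^{-\theta n}|\Omega_n|$, and let $b\in\cB^n$ be an $(R,\eta)$-belief system for $\mu$ on $(G,s)$ for every $G\in\cA$. Then there is a random triple $(G,G',c)$ with $G\in\cA$ and
\[
\E|G\setminus G'|\le(\theta+\eps)n,\qquad\E\|L_{R_0}(G',s,c)-\mu_{R_0}\|\le\eps,\qquad H(c\mid G)\ge n(\mathfrak B(b)-\eps).
\]
\end{lem}

\begin{proof}
Choose $R\ge R_0$ with $d(\fh_R(\mu)-\fh(\mu))\le\eps^2/8$. Let $P_v$ be the law of $(s_hy_h)_{h\ni v}$ under $b_v$. Apply Proposition~\ref{prop:plant} with accuracy $\eta$, and put $c=c(\sigma)$. Below, $o_\eta(1)$ may depend on $R$ but not on $\cB$.

By (a), $G'$ has at most $2\eta n$ inconsistent edges in expectation. By \eqref{eq:consistent}, $\sigma$ agrees with the labelling defined by $(G',s,c)$ outside an expected $o_\eta(1)n$ vertices. Fano's inequality gives $H(\sigma\mid c,G')\le o_\eta(1)n$. The $\sigma_v$ are independent, so the law of large numbers gives $\E\|L_R(G',s,c)-\mu_R\|\le o_\eta(1)$ for large $n$.

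By (b), (d) and Proposition~\ref{prop:upper},
\[
n\mathfrak B(b)+\Delta-o_\eta(1)n\le H(c\mid G,\bG')\le H(c\mid\bG')\le n\fh_R(\mu)+o_\eta(1)n .
\]
The first inequality gives the bound on $H(c\mid G)$. Since $\mathfrak B(b)\ge\fh(\mu)-\eta$, we also get $\sqrt{N\Delta}\le\eps n/2$ for small $\eta$. Now use (c).
\end{proof}

\begin{lem}\label{lem:hf}
If $\mu$ is typical, then $\fh(\mu)\le\ff(\mu)$.
\end{lem}

\begin{proof}
Fix $R_0$ and $\eta_0>0$, and let $\eps_0$ be given by Lemma~\ref{lem:first}. Since $\mu$ is typical, that lemma implies $\ff_{R_0}(\mu)+\eta_0\ge0$. Let $\eps>0$, and take $R$ and $\eta$ from Lemma~\ref{lem:transfer}.

By Proposition~\ref{prop:beliefs}, along a subsequence a positive proportion of pairs $(G,s)$ both satisfy the conclusion of Lemma~\ref{lem:first} and have an $(R,\eta)$-belief system in $\cB^n$. There are only $e^{O(n)}$ pairs $(s,b)$. So one such pair works for all $G$ in a set $\cA$ with $|\cA|\ge e^{-O(n)}|\Omega_n|$.

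Apply Lemma~\ref{lem:transfer} with $\theta=O(1/\log n)$. Then $\E\|L_{R_0}(G,s,c)-\mu_{R_0}\|\le C\eps$, where $C$ depends only on $d$ and $R_0$. Splitting according to whether this distance exceeds $\eps_0$, we find
\[
n(\fh(\mu)-2\eps)\le H(c\mid G)\le\log2+n(\ff_{R_0}(\mu)+\eta_0)+\frac{C\eps}{\eps_0}\,n\log|\Sigma| .
\]
Let $n\to\infty$, then $\eps\to0$, and then $\eta_0\to0$.
\end{proof}

Let $\mu$ be typical. The constant beliefs $b_v=P$ have $p_h=p=\check p$ and $\mathfrak B(b)=\ff_R(\mu)\ge\ff(\mu)\ge\fh(\mu)$. So they form a belief system on every $(G,s)$. Lemma~\ref{lem:transfer} now gives the following statement. For all $R$, $\eps$ and large $n$, for every $s$, and for every $\cA$ with $|\cA|\ge n^{-\theta n}|\Omega_n|$, there is a random triple with $G\in\cA$ and
\begin{equation}\label{eq:final}
\E|G\setminus G'|\le(\theta+\eps)n,\qquad\E\|L_R(G',s,c)-\mu_R\|\le\eps,\qquad H(c\mid G)\ge n(\ff(\mu)-\eps).
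\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
Apply \eqref{eq:final} with $\eps'$ in place of $\eps$. If the conclusion fails, Markov's inequality gives $(1-\eps'/\eps)(\theta+\eps)\le\theta+\eps'$. This is false for small $\eps'$.\qed

\subsection{Proof of Theorem~\ref{thm:tail}}
We treat $F=\log Z$. For $F=\max\cE$, omit the entropy terms throughout. We have $\cE_{G,s}(c)=n\,\mathfrak e(L(G,s,c))$, where $\mathfrak e(\mu)$ is a linear function of $\mu_1$. Put $F_*=\limsup\E F/n$. By bounded differences \cite{Wor}, $(F-\E F)/n\to0$ in probability.

We claim that some typical $\mu$ has $\ff(\mu)+\mathfrak e(\mu)\ge F_*$. Suppose not. Then each process has a neighbourhood such that, with probability tending to one, the colourings with $L(G,s,c)$ in that neighbourhood contribute at most $e^{n(F_*-\eta)}$ to $Z$, for some $\eta>0$. For a typical process this follows from Lemma~\ref{lem:first}. For any other process there are no such colourings, with probability tending to one. The set of processes is compact, so finitely many of these neighbourhoods cover it. This contradicts the definition of $F_*$.

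Fix such a $\mu$ and $0\le\theta<x/D$. Suppose that, for some $s$, the set $\cA=\{G:F(G,s)\le(F_*-x)n\}$ has at least $n^{-\theta n}|\Omega_n|$ elements. Take the triple from \eqref{eq:final}. We have $|\cE_{G,s}(c)-\cE_{G',s}(c)|\le D|G\setminus G'|$. So the Gibbs variational principle gives
\[
(F_*-x)n\ge\E F(G,s)\ge H(c\mid G)+\E\cE_{G,s}(c)\ge(F_*-D\theta-O(\eps))n .
\]
This is impossible for small $\eps$ and large $n$. A union bound over the $2^N$ choices of $s$ proves the tail estimate. In particular $\liminf\E F/n\ge F_*$, so $F/n\to F_*$ in probability.\qed

\subsection{Proof of Theorem~\ref{thm:sharp}}
(1) Fix $x/x_0<\kappa<1$, and prescribe $\lceil\kappa n/k\rceil$ disjoint copies of $\Gamma$ on the first vertices. This event has probability at least $n^{-(\kappa d/2+o(1))n}$. The remaining vertices carry an independent configuration model, which is simple with probability bounded away from zero. Since $F$ is additive over components, $F/n$ converges conditionally to $F_*-\kappa x_0<F_*-x$. Let $\kappa\downarrow x/x_0$.

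(2) H\"aggkvist and Hell \cite{HH} proved that there is a finite triangle-free graph $Q$ to which every triangle-free graph of maximum degree at most $d$ admits a homomorphism. Let $\Sigma$ be the vertex set of $Q$, with the trivial involution. Let $\Phi_1=0$, and let $\Phi_2$ be the adjacency matrix of $Q$. Then $D=1$. Also $F_*=d/2$, because the expected number of cycles of length at most three in $G$ is bounded.

If $G$ contains $k=\lceil xn\rceil$ vertex-disjoint triangles, then $F\le(F_*-x)n$. There are $n^{2k}e^{O(n)}$ families of $k$ disjoint triples of vertices. Each family spans triangles with probability at least $N^{-3k}$. A single graph contains at most $2^{N/2}$ such families of triangles. So the probability that $G$ contains one is at least $n^{-k}e^{-O(n)}$. Theorem~\ref{thm:tail} gives the matching upper bound.\qed

\end{document}
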